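\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
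\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\title[The uniqueness threshold for weak solutions of KdV]{Gauge transform for weak solutions of the Korteweg-de Vries equation and the sharp threshold for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A02, 35A22, 35D30, 35Q53}
\keywords{Korteweg-de Vries equation, gauge transform, weak solutions, uniqueness, convex integration.}

\begin{document}

\begin{abstract}
We study distributional solutions of the Korteweg-de Vries equation (KdV), on the line or on the circle, which are square integrable in space-time. We prove that such solutions are unique in $C_tH^s_x$ if and only if $s>-\frac34$. Above this exponent, a Miura-type gauge transform applies to every weak solution and forces it to conserve the $L^2$-norm. At the exponent $-\frac34$, every $H^1$ initial datum, including zero, has infinitely many weak solutions. We construct them by convex integration, with the high$\times$high$\to$low part of the gauge as a corrector. In particular, the $H^{-1}$ solutions of KdV on the line are not characterized by the distributional form of the equation.
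\end{abstract}

\maketitle

\section{Introduction}

\subsection{Korteweg-de Vries equation}

Let $\X$ be the line $\R$ or the circle $\T=\R/2\pi\Z$. This paper concerns real-valued solutions of
\begin{equation}\label{kdv}\tag{KdV}
\dt u+\dx^3u=\dx(u^2),\qquad (t,x)\in[0,T]\times\X ,
\end{equation}
the classical model for long, weakly nonlinear waves traveling in one direction.

The construction of a flow for \eqref{kdv} in Sobolev spaces is by now well understood. Bourgain \cite{Bourgain} obtained global well-posedness in $L^2(\X)$. Contraction arguments then reached $H^s(\R)$ for $s>-\frac34$ \cite{KPV96} and for $s=-\frac34$ \cite{CCT,Guo,Kishimoto}. Using complete integrability, Kappeler and Topalov \cite{KT} on the circle, and Killip and Vi\c{s}an \cite{KV} on the line, extended the flow continuously to $H^{-1}$. No lower exponent is possible on the line \cite{Molinet}.

These theorems single out a solution either by membership in an auxiliary space or as a limit of smooth solutions. Whether the equation itself singles it out is a different question. To give $\dx(u^2)$ its usual meaning, one only needs $u$ to be square integrable in space \emph{and time}.

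\begin{definition}\label{def:weak}
A \emph{weak solution} is a function $u\in L^2((0,T)\times\X)$ which satisfies \eqref{kdv} in $\mathcal D'((0,T)\times\X)$.
\end{definition}

A weak solution has $\dt u\in L^1_tH^{-3}_x$. Hence it belongs to $C([0,T];H^{-3})$ and has a well-defined initial datum.

Zhou \cite{Zhou} proved that weak solutions on the line are unique in $L^\infty_tL^2_x$. Babin, Ilyin, and Titi \cite{BIT} proved uniqueness in $C_tL^2_x$ on the circle. Non-uniqueness is known for generalized notions of solution, in which $u^2$ is not required to be a function: see Christ \cite{Christ} and, for a construction by convex integration, Gismondi, Ma, Pathak, and Radu \cite{GMPR}.

Between these two groups of results lie the genuine distributional solutions with values in a negative Sobolev space. They arise naturally. By local smoothing, the $H^{-1}(\R)$ solutions of Buckmaster and Koch \cite{BK} and of \cite{KV} are locally square integrable in space-time and solve \eqref{kdv} in distributions. Killip, Murphy, and Vi\c{s}an \cite{KMV} asked whether the $H^{-1}$ solutions are unique in some intrinsic sense. Ouyang \cite{Ouyang} recently proved this on the line for \emph{Green solutions}, which are defined through identities for the diagonal Green's function of the Lax operator. For the distributional formulation we are not aware of any result, positive or negative, in $C_tH^s_x$ with $s<0$. The following theorem covers every $s$.

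\begin{theorem}\label{thm:main}
Let $\X=\R$ or $\X=\T$, and let $T>0$.

\smallskip\noindent
{\rm(i)} If $s>-\frac34$, then two weak solutions in $L^\infty([0,T];H^s(\X))$ with the same initial datum coincide.

\smallskip\noindent
{\rm(ii)} For every $u_0\in H^1(\X)$, there are infinitely many weak solutions in $C([0,T];H^{-\frac34}(\X))$ with initial datum $u_0$.

\smallskip\noindent
{\rm(iii)} On $\T$, the weak solutions in $C([0,T];H^{-\frac34})$ are dense among all paths in this space whose spatial mean is constant in time. Moreover, there is a nonzero weak solution in this space with $u(0)=u(T)=0$.
\end{theorem}

Thus uniqueness in $C_tH^s_x$ holds exactly when $s>-\frac34$. Part (i) lowers the exponent of \cite{Zhou,BIT} from $0$ to the optimal range. Part (ii) shows that the distributional formulation does not answer the question of \cite{KMV}, even for $u_0=0$. Uniqueness already fails in $H^{-3/4}(\R)$, where \eqref{kdv} can be solved by a contraction argument. The threshold is also the same on the line and on the circle.

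The more precise statements are Theorems~\ref{thm:rigid} and~\ref{thm:flex} below.

\subsection{Gauge transform for weak solutions}

Our starting point is the recent work of Chapouto, Correia, and Ramos \cite{CCR}. They write the unknown as a quadratic function of a new unknown,
\begin{equation}\label{ccr}
u=z+\tfrac13\big(\dx^{-1}\mathbf 1_{|D|\ge1}z\big)^2 .
\end{equation}
This invertible version of the Miura map absorbs all the boundary terms of an infinite normal form reduction, and it removes the high$\times$high$\to$low interactions from the equation. In \cite{CCR}, \eqref{kdv} and the gauged equation are shown to be equivalent for smooth solutions, and the latter is used to extend the flow to Fourier-Lebesgue spaces.

We ask instead whether a given \emph{weak} solution obeys the gauged dynamics. The interactions that \eqref{ccr} removes are exactly the ones through which arbitrarily high frequencies can act on the low ones, so they decide uniqueness. We replace the cutoff in \eqref{ccr} by a large parameter $\kappa$, that is, we use $(\dx+\kappa)^{-1}$ in place of $\dx^{-1}\mathbf 1_{|D|\geq1}$. In terms of $\phi=(\dx+\kappa)^{-1}z$, the gauge reads
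\begin{equation}\label{gauge}
u=\dx\phi+\kappa\phi+\tfrac13\phi^2,\qquad \phi=:\Gc_\kappa[u].
\end{equation}
This is Gardner's form of the Miura map \cite{MGK}. Smooth solutions conserve $\|\phi\|_{L^2}$, a quantity closely related to the low regularity conservation laws of \cite{BK,KVZ}.

\begin{theorem}\label{thm:rigid}
Let $s>-\frac34$, and let $u\in L^\infty([0,T];H^s(\X))$ be a weak solution. Then, for every sufficiently large $\kappa$, the norm $\|\Gc_\kappa[u(t)]\|_{L^2}$ is independent of $t$. Consequently, $u\in C([0,T];L^2(\X))$ and $\|u(t)\|_{L^2}$ is independent of $t$.
\end{theorem}

\begin{remark}
On $\T$, Definition~\ref{def:weak} only asks that the nonlinearity make sense. In particular, a datum in $H^s(\T)\setminus L^2(\T)$ with $s>-\frac34$ has no distributional solution in $L^\infty_tH^s_x$.

On $\R$, one may also consider solutions which are only \emph{locally} square integrable. Theorem~\ref{thm:main}~(ii) of course gives non-uniqueness in this larger class. We do not prove that part (i) extends to it.
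\end{remark}

\subsection{From subsolutions back to KdV}

If weak solutions $u_n$ converge weakly to $v$, then $u_n^2$ may converge to $v^2+R$ with a defect $R\ge0$. Conversely, we show that any continuous defect can be realized. Set $\LL=\dt+\dx^3$.

\begin{definition}
A \emph{subsolution} is a pair $(v,R)$ of continuous functions on $[0,T]\times\X$ such that $v\in C([0,T];L^2(\X))$, $R\in L^1((0,T)\times\X)$,
\begin{equation}\label{sub}
\LL v=\dx(v^2+R)\quad\text{in }\mathcal D',\qquad\text{and}\qquad R\ge0 .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:flex}
Let $(v,R)$ be a subsolution and $\eta>0$. Then there is a weak solution $u\in C([0,T];H^{-\frac34}(\X))$ with $u(0)=v(0)$, $u(T)=v(T)$, and
\[
\|u-v\|_{L^\infty_tH^{-3/4}_x}\le\eta,\qquad \|u-v\|_{L^2_{t,x}}^2\le C\|R\|_{L^1_{t,x}},
\]
where $C$ is an absolute constant.
\end{theorem}

The proof is by convex integration, in the form introduced for fluid equations by De Lellis and Sz\'ekelyhidi \cite{DS}. We borrow the use of intermittent building blocks from Buckmaster and Vicol \cite{BV}, that of traveling blocks with a temporal corrector from Buckmaster, Colombo, and Vicol \cite{BCV}, and that of concentration in time from Cheskidov and Luo \cite{CL}. Since the equation is scalar and $u^2\geq0$, we must in addition keep $R$ nonnegative at every stage.

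\subsection{Origin of the exponent}\label{sub:origin}

The following discussion is only a guide to the proofs. Let $\dx p$ be an Airy wave packet of frequency $M$, height $B$, and width $M^{-1/2}$. It crosses a unit interval in time $M^{-2}$, and it does not disperse during this time. We create it at one end of the interval and destroy it at the other. This requires a force $\LL p$ of size $BM$, while the packet produces a term $(\dx p)^2$ of size $B^2$.

The gauge \eqref{ccr} suggests adding the low frequency part of $\frac13p^2$ to the packet. This corrector converts a rapid succession of packets into a steady force on the low frequencies. The steady force outweighs the cost of the packets when $B\gg M$. Since $\|\dx p\|_{H^s}\sim BM^{s-1/4}$, the packets can then be small in $H^s$ if $s<-\frac34$.

At $s=-\frac34$, one family of packets removes only a small fraction of the defect. However, the force that creates and destroys them has mean zero, and the part of the defect that pays for it can be used again at a higher frequency, as in a Riesz product. The fractions removed add up, while the $H^{-3/4}$-norms add in $\ell^2$. This gives the endpoint.

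For $s>-\frac34$, we need to exclude every mechanism of this kind. The key is Lemma~\ref{lem:mod}, which shows that the high frequencies of a weak solution are close to free waves over the crossing time. This allows us to exploit the resonance relation in the error term of the gauged equation.

\subsection{Organization and notation}

In Section~\ref{sec:gauge}, we study the gauge transform and derive the gauged equation for a regularized weak solution. Section~\ref{sec:multi} contains the multilinear estimates for its error term. In Section~\ref{sec:pert}, we construct perturbations of subsolutions. The main results are proved in Section~\ref{sec:proofs}. Section~\ref{sec:pert} can be read independently of Sections~\ref{sec:gauge} and~\ref{sec:multi}.

We write $A\les B$ if $A\le CB$, and $\jb{x}=(1+x^2)^{1/2}$. The Airy group is $S(t)=e^{-t\dx^3}$. Fix an even function $\varphi\in C_c^\infty((-2,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Let $P_{\le N}$ be the multiplier with symbol $\varphi(\xi/N)$. For dyadic $N\geq2$, put $P_N=P_{\le N}-P_{\le N/2}$, and put $P_1=P_{\le1}$. Double integrals are over time and space.

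\section{Gauge transform}\label{sec:gauge}

\subsection{Properties of the gauge transform}

For $\kappa\ge1$, let $J_\kappa=(\dx+\kappa)^{-1}$. Given $\phi$, we denote the linearization of \eqref{gauge} and its transpose by
\[
\Ac=\dx+\kappa+\tfrac23\phi,\qquad \Ac^*=-\dx+\kappa+\tfrac23\phi .
\]

\begin{lemma}\label{lem:gauge}
Let $A\geq1$ and $\kappa\ge CA^2$, with $C$ a large absolute constant. For $\|v\|_{H^{-3/4}}<A$, the equation $v=\dx\phi+\kappa\phi+\frac13\phi^2$ has a unique solution $\phi=\Gc_\kappa[v]$ with $\|\phi\|_{L^2}\le2A$. It has the following properties.

\smallskip\noindent
{\rm(i)} The map $\Gc_\kappa$ is Lipschitz from the $H^{-1}$-norm to the $L^2$-norm, and
\begin{equation}\label{limit}
\lim_{\kappa\to\infty}\kappa\|\Gc_\kappa[v]\|_{L^2}=\|v\|_{L^2}\in[0,\infty].
\end{equation}

\noindent
{\rm(ii)} The operators $\Ac$ and $\Ac^*$ are isomorphisms from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$, with bounds depending only on $A$ and $\kappa$.

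\smallskip\noindent
{\rm(iii)} Let $g=(\Ac^*)^{-1}\phi$. With constants depending on $A$ and $\kappa$,
\begin{equation}\label{gbounds}
\|g\|_{L^\infty}+\|\dx g\|_{L^4}\les1,\qquad \|\dx g\|_{L^\infty}\les1+\|v\|_{L^2}.
\end{equation}
For every integer $k\ge0$, the maps $v\mapsto\phi$ and $v\mapsto g$ are $C^1$ from $H^k$ to $H^{k+1}$.
\end{lemma}

\begin{proof}
The equation is $\phi=J_\kappa(v-\frac13\phi^2)$. In both geometries, the kernel of $J_\kappa$ has $L^2$-norm $\les\kappa^{-1/2}$. Hence
\[
\|J_\kappa v\|_{L^2}\le\|v\|_{H^{-1}},\qquad \|J_\kappa(\phi\psi)\|_{L^2}\les\kappa^{-1/2}\|\phi\|_{L^2}\|\psi\|_{L^2}.
\]
The contraction principle gives existence, uniqueness, and the Lipschitz bound. It also gives $\|\phi\|_{L^2}=(1+O(A\kappa^{-1/2}))\|J_\kappa v\|_{L^2}$. Since $\kappa\|J_\kappa v\|_{L^2}$ increases to $\|v\|_{L^2}$, we obtain \eqref{limit}.

Next, $\Ac=(\dx+\kappa)(1+\frac23J_\kappa\phi)$, and the last factor is inverted on $L^2$ by a Neumann series. So $\Ac:L^2\to H^{-1}$ is an isomorphism. The same holds for $\Ac^*$, and (ii) follows by duality.

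From the equation and the embeddings $L^1\subset H^{-3/4}$ and $H^{1/4}\subset L^4$, we have
\[
\|\phi\|_{L^4}\les\|v\|_{H^{-3/4}}+\|\phi\|_{L^2}^2\les1,\qquad
\|\phi\|_{H^1}\les\|v\|_{L^2}+\|\phi\|_{L^4}^2 .
\]
By (ii), $\|g\|_{H^1}\les1$. Now \eqref{gbounds} follows from $\dx g=\kappa g+\frac23\phi g-\phi$. Higher regularity follows by bootstrapping in the two equations. The $C^1$ dependence follows from the implicit function theorem.
\end{proof}

\subsection{Deriving the gauged equation}

The next two identities are classical when $E=0$. We need them with an error term.

\begin{lemma}\label{lem:alg}
Let $v\in W^{1,1}([0,T];H^k)$ for every $k$, with $\sup_t\|v(t)\|_{H^{-3/4}}<A$. Let $\phi$ and $g$ be as in Lemma~\ref{lem:gauge}, and set
\[
E=\LL\phi-\dx\big(\kappa\phi^2+\tfrac29\phi^3\big).
\]
Then
\begin{align}
\Ac E&=\LL v-\dx(v^2),\label{id1}\\
\Ac^*(\LL g-2v\,\dx g)&=(1-\tfrac23g)E.\label{id2}
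\end{align}
\end{lemma}

\begin{proof}
Let $q=\kappa\phi+\frac13\phi^2$. Then $v=\phi_x+q$ and $E=\LL\phi-2q\phi_x$. Identity \eqref{id1} follows from
\[
\LL v=\Ac\LL\phi+2\phi_x\phi_{xx},\qquad 2vv_x=\Ac(2q\phi_x)+2\phi_x\phi_{xx}.
\]

For \eqref{id2}, let $\beta=\kappa+\frac23\phi$ and $\gamma=1-\frac23g$. Then
\[
\gamma_x=\beta\gamma-\kappa,\qquad 2v=3\beta_x+\tfrac32(\beta^2-\kappa^2),\qquad
\tfrac23E=\LL\beta-\tfrac32(\beta^2-\kappa^2)\beta_x .
\]
The first relation gives $(\dx-\beta)\gamma_t=\beta_t\gamma$ and $(\dx-\beta)\gamma_x=\beta_x\gamma$. With $B=-\beta_x-\frac12\beta^2+\frac32\kappa^2$, it also gives $\gamma_{xxx}-2v\gamma_x=-B_x\gamma+B\gamma_x$. Therefore
\[
(\dx-\beta)(\LL\gamma-2v\gamma_x)=(\beta_t-B_{xx}+\beta B_x+B\beta_x)\gamma=\tfrac23E\gamma ,
\]
which is \eqref{id2}.
\end{proof}

Now let $u\in L^\infty_tH^s_x$ be a weak solution, with $s>-\frac34$. Choose $A\geq1$ with $A>\|u\|_{L^\infty_tH^s_x}$, and fix $\kappa\geq CA^2$. For dyadic $M\geq2$, set
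\begin{equation}\label{RM}
v_M=P_{\le M}u,\qquad R_M=P_{\le M}(u^2)-v_M^2 .
\end{equation}
Then $v_M$ satisfies the hypotheses of Lemma~\ref{lem:alg}, and $\LL v_M=\dx(v_M^2+R_M)$. Since $u\in L^2_{t,x}$,
\begin{equation}\label{RMsmall}
\|R_M\|_{L^1_{t,x}}\to0\quad\text{as }M\to\infty .
\end{equation}
Let $\phi_M$, $g_M$, and $E_M$ be the functions associated with $v_M$.

\begin{proposition}\label{prop:gauged}
For every $\zeta\in C_c^\infty((0,T))$,
\begin{equation}\label{flux}
\frac12\int\zeta'(t)\|\phi_M(t)\|_{L^2}^2\,dt=\iint\zeta\,\dx g_M\,R_M .
\end{equation}
Moreover, uniformly in $M$,
\begin{equation}\label{gM}
\|\dx g_M\|_{L^\infty_tL^4_x}\les1,\qquad \|\LL g_M\|_{L^1_tL^\infty_x}\les M^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{id1}, $\Ac E_M=\dx R_M$. Hence
\[
\frac12\frac{d}{dt}\|\phi_M\|_{L^2}^2=\int\phi_ME_M\,dx=\int(\Ac^*g_M)E_M\,dx=-\int\dx g_M\,R_M\,dx,
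\]
which gives \eqref{flux}. The first bound in \eqref{gM} is contained in \eqref{gbounds}.

The function $R_M$ has frequencies $|\xi|\le4M$. By Lemma~\ref{lem:gauge}~(ii) and Bernstein's inequality,
\[
\|E_M\|_{L^1_tL^2_x}\les\|R_M\|_{L^1_tL^2_x}\les M^{1/2}.
\]
By \eqref{id2} and \eqref{gbounds}, we conclude that
\[
\|\LL g_M\|_{L^1_tL^\infty_x}\les\|v_M\|_{L^2_tL^\infty_x}\|\dx g_M\|_{L^2_tL^\infty_x}+\|E_M\|_{L^1_tL^2_x}\les M^{1/2}.\qedhere
\]
\end{proof}

\section{Multilinear estimates}\label{sec:multi}

In this section, $u\in L^\infty_tH^s_x$ is a weak solution and
\[
s=-\tfrac34+2\delta,\qquad 0<\delta\le\tfrac18 .
\]
Implicit constants may depend on $u$, $\delta$, $\kappa$, and the time cutoffs. Our goal is the following result.

\begin{proposition}\label{prop:flux}
For every $\zeta\in C_c^\infty((0,T))$, we have $\iint\zeta\,\dx g_M\,R_M\to0$ as $M\to\infty$.
\end{proposition}

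The convergence \eqref{RMsmall} does not suffice, since we have no uniform bound for $\dx g_M$ in $L^\infty_{t,x}$ when $s\le-\frac12$. We postpone the proof to Subsection~\ref{sub:flux}.

\subsection{Linear estimates}

\begin{lemma}\label{lem:lin}
For dyadic $K\ge2$ and $0<|t|\le4$,
\begin{equation}\label{disp}
\|P_K^2\dx^2S(t)\|_{L^1\to L^\infty}\les K^{3/2}|t|^{-1/2}(1+K^2|t|).
\end{equation}
For dyadic $N\geq1$ and $t\in\R$,
\begin{equation}\label{Linfty}
\|S(t)P_{\le2N}\|_{L^\infty\to L^\infty}\les(1+N^3|t|)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
On $\R$, the kernel in \eqref{disp} is $O(K^2(K|t|)^{-1/2})$ by van der Corput's lemma. For $|x|\ge C(1+K^2|t|)$, it is $O(K|x|^{-2})$ by two integrations by parts. Summing over the translates by $2\pi\Z$ gives the bound on $\T$.

For \eqref{Linfty}, we rescale to $N=1$ and use $\|\check{\mathfrak m}\|_{L^1}\les\|\mathfrak m\|_{L^2}^{1/2}\|\mathfrak m'\|_{L^2}^{1/2}$ for the symbol $\mathfrak m$. Periodization does not increase the $L^1$-norm of the kernel.
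\end{proof}

\subsection{Modulation of a weak solution}

Fix $\tilde\zeta\in C_c^\infty((0,T))$ equal to $1$ on $\supp\zeta$. Let $U=\tilde\zeta u$, extended by zero to all $t\in\R$. For $h\in\R$, define
\[
(\tau_hf)(t)=S(-h)f(t+h).
\]
Free waves are fixed by $\tau_h$.

\begin{lemma}\label{lem:mod}
For dyadic $K\ge2$ and $|h|\le K^{-2}$,
\begin{equation}\label{mod}
\|\tau_hP_KU-P_KU\|_{L^2_{t,x}}^2\les K^{-\delta}(K^2|h|)^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $h>0$. Let $V(t)=S(-t)P_KU(t)$. Writing $(\cdot,\cdot)$ for the inner product of $L^2(\X)$, define
\[
\cf(h)=\int(V(t+h),V(t))\,dt .
\]
The function $\cf$ is continuous, and $|\cf|\les1$ because $u\in L^2_{t,x}$. The left-hand side of \eqref{mod} equals $2(\cf(0)-\cf(h))$. Set
\[
H=K^{-2+\delta},\qquad \omega(h)=K^{-\delta}(K^2h)^{3/4}.
\]

\smallskip\noindent
\underline{Step 1.} We claim that, for $0<h\le H$ and $j=2,3$,
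\begin{equation}\label{second}
d_j(h):=2\cf(jh)-\cf((j+1)h)-\cf((j-1)h)=O(\omega(h)).
\end{equation}
With $D(t)=V(t+h)-V(t)$, we have $d_j(h)=\int(D(t+jh),D(t))\,dt$. By the equation, $D=D_0+D_1$, where
\[
D_0(t)=\int_t^{t+h}\tilde\zeta'S(-t')P_Ku\,dt',\qquad
D_1(t)=\int_t^{t+h}\tilde\zeta\,S(-t')P_K\dx(u^2)\,dt' .
\]
Since $\|D_0\|_{L^2_{t,x}}\les h$ and $\|D\|_{L^2_{t,x}}\les1$, the terms containing $D_0$ contribute $O(h)=O(\omega(h))$.

We estimate the remaining term in two ways. First, $\|D(t)\|_{L^2}+\|D_0(t)\|_{L^2}\les K^{-s}$, so
\[
|(D_1(t+jh),D_1(t))|\les K^{-2s}.
\]
Second, let $\nu(t)=\int_t^{t+h}|\tilde\zeta(t')|\,\|u(t')\|_{L^2}^2\,dt'$, so that $\int\nu\,dt\les h$. A time in $[t,t+h]$ and a time in $[t+jh,t+(j+1)h]$ are at distance between $h$ and $4h$. Thus \eqref{disp} gives
\[
|(D_1(t+jh),D_1(t))|\les K^{3/2+\delta}h^{-1/2}\nu(t)\nu(t+jh).
\]
We take the geometric mean of the two bounds and integrate in $t$. The result is
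\[
K^{-s+\frac34+\frac\delta2}h^{3/4}=K^{-3\delta/2}(K^2h)^{3/4}\le\omega(h),
\]
which proves \eqref{second}.

\smallskip\noindent
\underline{Step 2.} Let $e(h)=\cf(h)-\cf(2h)$. Then $e(2h)-2e(h)=2d_2(h)+d_3(h)$, so
\[
|e(h)|\le\tfrac12|e(2h)|+C\omega(h)\qquad\text{for }0<h\le H .
\]
Given $h\le K^{-2}$, let $n$ be the largest integer with $2^nh\le H$. Iterating, we obtain
\[
|e(h)|\les2^{-n}+\sum_{i<n}2^{-i}\omega(2^ih)\les\frac hH+\omega(h)\les\omega(h).
\]
Finally, $\cf(0)-\cf(h)=\sum_{i\ge1}e(2^{-i}h)\les\omega(h)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:flux}}\label{sub:flux}

Let $f_N=\zeta P_N\dx g_M$. By \eqref{gM} and Bernstein's inequality,
\begin{equation}\label{fN}
\|f_N\|_{L^\infty_{t,x}}\les N^{1/4},\qquad \|\LL f_N\|_{L^1_tL^\infty_x}\les NM^{1/2}.
\end{equation}
Only the frequencies $N\le8M$ contribute to $\iint\zeta\,\dx g_M\,R_M$, and the contribution of $N=1$ tends to zero by \eqref{RMsmall}. It therefore suffices to prove that
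\begin{equation}\label{goal}
\Big|\iint f_NR_M\Big|\les M^{-\delta/2}\qquad\text{for }2\le N\le8M .
\end{equation}

Let $\check\varphi$ be the kernel of $P_{\le1}$ on $\R$. We use the commutator identity of Constantin, E, and Titi \cite{CET}. For $t\in\supp\zeta$, it reads
\[
R_M=\int_\R\check\varphi(y)\big(U(\cdot-y/M)-U\big)^2dy-(U-P_{\le M}U)^2 .
\]
The symbol of the difference operator in the integral is $O(\jb y\min(1,|\xi|/M))$, and $\check\varphi$ is a Schwartz function. Hence it is enough to prove \eqref{goal} with $R_M$ replaced by $w^2$, where $w$ is obtained from $U$ by a spatial Fourier multiplier bounded by $\min(1,|\xi|/M)$.

For dyadic $N_1\ge N_2$, put
\[
w_i=P_{N_i}w,\qquad \epsilon_i=\min(1,N_i/M),\qquad \Tc(f,w_1,w_2)=\iint fw_1w_2 .
\]
Then
\begin{equation}\label{wi}
\|w_i\|_{L^2_{t,x}}\les\epsilon_i,\qquad\|w_i\|_{L^\infty_tL^2_x}\les\epsilon_iN_i^{\frac34-2\delta}.
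\end{equation}
We claim that
\begin{equation}\label{tri}
|\Tc(f_N,w_1,w_2)|\les\epsilon_1\epsilon_2\,N_1^{-\delta/2}\Big(1+\frac M{N_1}\Big)^{1/2}\Big(\frac{N_1}{N_2}\Big)^{3/4}.
\end{equation}
We may assume that $N_1\sim\max(N,N_2)$, since otherwise the left-hand side vanishes.

\smallskip\noindent
\underline{\textbf{Case 1:} $N_2=1$.} By \eqref{fN} and \eqref{wi}, the left-hand side of \eqref{tri} is $O(\epsilon_1\epsilon_2N_1^{1/4})$, which suffices.

\smallskip\noindent
\underline{\textbf{Case 2:} $N_2\ge2$.} Let $L=NN_1N_2$ and $N_*=\min(N,N_2)$, so that $L\sim N_1^2N_*$. If $\xi+\xi_1+\xi_2=0$ and the three frequencies lie in the respective supports, then
\[
|\xi^3+\xi_1^3+\xi_2^3|=3|\xi\xi_1\xi_2|\ge\tfrac38L .
\]
Applying $\tau_h$ to all three arguments of $\Tc$ multiplies its symbol by $e^{-3ih\xi\xi_1\xi_2}$. Choose a Schwartz function $\psi$ with $\int\psi=1$ and $\supp\widehat\psi\subset[-\frac14,\frac14]$. Then
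\[
\int L\psi(Lh)\,\Tc(\tau_hf_N,\tau_hw_1,\tau_hw_2)\,dh=0 .
\]
Consequently, $\Tc(f_N,w_1,w_2)$ is the average, against $L\psi(Lh)\,dh$, of
\begin{equation}\label{three}
\Tc(f_N,w_1-\tau_hw_1,w_2)+\Tc(f_N,\tau_hw_1,w_2-\tau_hw_2)+\Tc(f_N-\tau_hf_N,\tau_hw_1,\tau_hw_2).
\end{equation}

We split $h$ into $O(\jb{Lh})$ steps of length at most $\min(L^{-1},N_1^{-2})$ and apply Lemma~\ref{lem:mod} to each step. This gives
\[
\|w_i-\tau_hw_i\|_{L^2_{t,x}}\les\epsilon_i\jb{Lh}N_i^{\frac34-\frac\delta2}L^{-3/8}\les\epsilon_i\jb{Lh}N_1^{-\delta/2}N_*^{-3/8}.
\]
Since $N/N_*\les N_1/N_2$, the first two terms of \eqref{three} are bounded by
\[
C\epsilon_1\epsilon_2\jb{Lh}N_1^{-\delta/2}N^{1/4}N_*^{-3/8}\les\epsilon_1\epsilon_2\jb{Lh}N_1^{-\delta/2}(N_1/N_2)^{1/4}.
\]

For the third term, we write $\tau_hf_N-f_N=\int_0^h\tau_{h'}\LL f_N\,dh'$. By \eqref{Linfty}, \eqref{fN}, and $N^3/L\les N_1/N_2$,
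\[
\|f_N-\tau_hf_N\|_{L^1_tL^\infty_x}\les\jb{Lh}^{3/2}L^{-1}(N_1/N_2)^{1/2}NM^{1/2}.
\]
We place the other two factors in $L^\infty_tL^2_x$. By \eqref{wi}, the third term is bounded by
\[
C\epsilon_1\epsilon_2\jb{Lh}^{3/2}M^{1/2}(N_1/N_2)^{1/2}(N_1N_2)^{-\frac14-2\delta}
\les\epsilon_1\epsilon_2\jb{Lh}^{3/2}N_1^{-2\delta}\Big(\frac M{N_1}\Big)^{1/2}\Big(\frac{N_1}{N_2}\Big)^{3/4}.
\]
Averaging in $h$ proves \eqref{tri}.

\smallskip
It remains to sum \eqref{tri}. If $N_1\le2^{10}M$, then $\epsilon_1\epsilon_2\le N_1N_2/M^2$, and the sum over $N_2\le N_1$ is $O((N_1/M)^{3/2}N_1^{-\delta/2})$. If $N_1>2^{10}M$, then only $N_2\sim N_1$ contributes, and the sum is $O(N_1^{-\delta/2})$. Summing over $N_1$ gives \eqref{goal}. \qed

\section{Perturbations of subsolutions}\label{sec:pert}

Let $(v,R)$ be a subsolution. For $f\in C_c^\infty((0,T)\times\X)$, define
\begin{equation}\label{Rf}
R[f]=R+\LL f-2v\,\dx f-(\dx f)^2 .
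\end{equation}
The pair $(v+\dx f,R[f])$ satisfies the equation in \eqref{sub}, so it is a subsolution whenever $R[f]\ge0$. Perturbing successively by $f$ and $f'$ is the same as perturbing by $f+f'$. Since $\iint\LL f=0$,
\begin{equation}\label{energy}
\iint R-\iint R[f]=\|\dx f\|_{L^2_{t,x}}^2+2\iint v\,\dx f .
\end{equation}

By a \emph{rectangle} we mean a product of two nondegenerate compact intervals in $(0,T)\times\X$. On $\T$, the spatial side has length less than $2\pi$, so functions supported in a rectangle can be regarded as functions on $\R^2$. The aim of this section is the following proposition.

\begin{proposition}\label{prop:rect}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $(v,R)$ be a subsolution, let $Q$ be a rectangle on which $R\ge R_0$ for a constant $R_0>0$, and let $\eta>0$. Then there is $f\in C_c^\infty(\operatorname{int}Q)$ such that $R[f]\ge0$ and
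\[
\|\dx f\|_{L^1_{t,x}}+\|\dx f\|_{L^\infty_tH^{-3/4}_x}\le\eta,\qquad \iint R[f]\le\iint R-c_0R_0|Q| .
\]
\end{proposition}

After a translation, $Q=I\times[-\ell,3\ell]$ for some $\ell>0$. In this section, $o(1)$ refers to the limit $M\to\infty$ with all other data fixed. Implicit constants may depend on those data, unless they are called absolute.

\subsection{Wave trains}

Our waves have an envelope $W$ which consists of tall, narrow bumps at mutual distance $\ell$, grouped in long and widely separated trains.

\begin{lemma}\label{lem:W}
Fix $\lambda,m^*>0$, and put $\sigma=(\lambda M)^{1/2}$ and $W_0=\lambda M^2/m^*$. For large $M$, there is a smooth function $W>0$ on $\R$, with period $\Lambda=o(M^2)$ and mean value $1$, such that:
\begin{enumerate}
\item[(a)] $|W''|\le\sigma^2W$, and $|W^{(j)}|\les\sigma^jW$ for every $j$;
\item[(b)] $W\le(1+o(1))W_0$, and the mean value of $W^2$ is at least $(\pi^{-1}-o(1))W_0$;
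\item[(c)] $\int_y^{y+4\ell}W^2\le CW_0^2/\sigma$ for all $y$, with $C$ absolute;
\item[(d)] $W(y)\ge e^{-1/\nu}W(y-\ell)$ for all $y$, where $\nu=M^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\lfloor2\pi\nu W_0/(\sigma\ell)\rfloor$ and $\Lambda=n\ell$, so that $\Lambda=O(M^{7/4})$. Define
\[
W(y)=W_1\sum_{k\in\Z}w_k\sech(\sigma(y-k\ell)),\qquad w_k=e^{-\operatorname{dist}(k,n\Z)/\nu},
\]
where $W_1$ is chosen so that $W$ has mean value $1$. We have
\[
\sum_{k=1}^nw_k=(2+o(1))\nu,\qquad\sum_{k=1}^nw_k^2=(1+o(1))\nu,\qquad\int_\R\sech=\pi,\qquad\int_\R\sech^2=2 .
\]
Hence $W_1=(1+o(1))W_0$. Dropping the cross terms, we see that the mean value of $W^2$ is at least $(2+o(1))W_1^2\nu/(\sigma\Lambda)=(\pi^{-1}+o(1))W_0$. The upper bound in (b) holds because $\sigma\ell\to\infty$. Together with $\int_y^{y+4\ell}W\le4\pi W_1/\sigma$, it gives (c). Property (a) follows from $|\sech''|\le\sech$ and $|\sech^{(j)}|\les\sech$. Property (d) follows from $w_{k-1}\le e^{1/\nu}w_k$.
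\end{proof}

\subsection{One step of the construction}

Fix $b\in C_c^\infty((-\ell,3\ell))$ with $0\le b\le1$ and $b=1$ on $[0,2\ell]$. A \emph{profile} on $I$ is a nonnegative function $r\in C_c^\infty(\operatorname{int}I\times(0,\ell))$. For such $r$ and $\theta\geq0$, we write
\begin{gather*}
r^\ell(t,x)=r(t,x-\ell),\qquad m[r](t)=\int r(t,x)\,dx,\\
\Dc_\theta[r]=r+r^\ell+\theta\,m[r](t)\,b(x).
\end{gather*}
We will keep $R$ above $\Dc_\theta[r]$. The terms $r^\ell$ and $r$ pay for creating and destroying the waves, and they are restored at the end of the step. Only the third term is consumed.

\begin{lemma}\label{lem:step}
Let $(v,R)$ be a subsolution and $0<2\lambda\le\theta$. Let $r\not\equiv0$ be a profile on $I$ such that $R>\Dc_\theta[r]$ on $Q$. Write $m=m[r]$ and $m^*=\sup m$. Then, for all large $M\in\frac\pi\ell(2\mathbb N+1)$, there are $f\in C_c^\infty(\operatorname{int}Q)$ and a profile $r'$ on $I$ such that
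\begin{equation}\label{keep}
R[f]>\Dc_{\theta-2\lambda}[r']\quad\text{on }Q .
\end{equation}
Moreover, with an absolute constant $C_0$,
\begin{align}
\iint r'&=\iint r+o(1),\label{a}\\
\|\dx f\|_{L^1_{t,x}}+\|\dx f\|_{L^\infty_tH^{-1}_x}&=o(1),\label{b}\\
\|\dx f\|_{L^\infty_tH^{-3/4}_x}&\le C_0\lambda^{3/4}+o(1),\label{c}\\
\iint R-\iint R[f]&\ge\frac{\lambda\ell}{36\pi m^*}\int m^2\,dt-o(1).\label{d}
\end{align}
\end{lemma}

\begin{proof}
\underline{Step 1. Definition of the perturbation.}
Let $\theta'=\theta-2\lambda$ and $\mu_0=\min_Q(R-\Dc_\theta[r])>0$. Fix $\mu>0$ with $\mu(1+4\ell\theta)\le\mu_0/2$. Choose $\chi\in C_c^\infty(\operatorname{int}Q)$ with $0\le\chi\le1$ and $\chi=1$ on a neighborhood of $\supp m\times\supp b$. Define
\[
a(t,x)=\int_{x-\ell}^xr(t,x')\,dx',\qquad \rho=\Dc_{2\lambda}[r]+\mu\chi^4,\qquad\tilde r=r+\mu\chi^4 .
\]
The function $a(t,\cdot)$ is supported in $(0,2\ell)$, so $\chi=b=1$ on $\supp a$. Furthermore,
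\begin{equation}\label{aprop}
\dx a=r-r^\ell,\qquad0\le a\le m,\qquad\int a\,dx=\ell m .
\end{equation}
We also have $\rho\les\chi^4$ and $|\dx\rho|+|\dx^2\rho|\les\chi^2$.

Let $W$ be as in Lemma~\ref{lem:W}. Let $\Psi$ be the primitive of $W-1$ which vanishes at $0$. It is periodic, and $|\Psi|\le\Lambda$. From now on, $W$ and $\Psi$ are evaluated at $x+3M^2t$, and $\vartheta=Mx+M^3t$. We set $f=p+c+d$, where
\[
p=\frac{aW}{3M^2}\cos\vartheta,\qquad c=\frac{\rho\,\Psi}{3M^2},\qquad d=\frac{\theta'b(x)}{3M^2}\int\tilde r\,\Psi\,dx' .
\]
The wave train is $\dx p$. The corrector $c$ plays the role of the high$\times$high$\to$low part of the gauge. Indeed, the low frequency part of $\frac13p^2$ is approximately that of $(\dx p)^2/(3M^2)$, and $\dx c\approx\rho W/(3M^2)$ is the same expression with $(\dx p)^2$ replaced by the larger quantity $\rho W$. The last term $d$ restores the form of $\Dc_{\theta'}$.

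The new profile is
\[
r'=e^{-1/\nu}\,rW(1-\cos\vartheta).
\]

\smallskip\noindent
\underline{Step 2. Pointwise estimates.}
We denote by $\Ec$ any function with $|\Ec|\le o(1)(1+\chi^4W)$ uniformly on $Q$. We will use that $W\les M^2$ and $|W^{(j)}|\les M^{j/2}W$.

For $F=aW/(3M^2)$, we have
\[
\LL p=(F_t-3M^2F_x+F_{xxx})\cos\vartheta-3MF_{xx}\sin\vartheta .
\]
Since $(\dt-3M^2\dx)W=0$, it follows from \eqref{aprop} that $F_t-3M^2F_x=-(r-r^\ell)W+\Ec$. Moreover, $F_{xxx}=\Ec$, and $3MF_{xx}=M^{-1}aW''+\Ec$. By Lemma~\ref{lem:W}~(a), $M^{-1}a|W''|\le\lambda mbW$. Thus
\begin{equation}\label{Lp}
\LL p\ge-(r-r^\ell)W\cos\vartheta-\lambda mbW+\Ec .
\end{equation}

For the corrector $c$, the product rule gives
\[
|\LL c-\rho(W-1)|\les\Lambda M^{-2}+M^{-2}+M^{-3/2}\chi^2W+M^{-1}\chi^4W .
\]
Since $M^{-3/2}\chi^2W\le M^{-1/2}\chi^4W+M^{-5/2}W=\Ec$, we obtain
\begin{equation}\label{Lc}
\LL c=\rho(W-1)+\Ec .
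\end{equation}
Similarly,
\begin{equation}\label{Ld}
\LL d=\theta'b\int\tilde r\,(W-1)\,dx'+O(\Lambda M^{-2}).
\end{equation}

The spatial derivatives satisfy
\begin{equation}\label{first}
\dx p=-\frac{aW}{3M}\sin\vartheta+O(M^{-3/2}\chi^4W),\qquad
|\dx c|+|\dx d|\les o(1)+M^{-2}\chi^4W .
\end{equation}
As $v$ is bounded on $Q$, it follows that $v\,\dx f=\Ec$. Also $(\dx c+\dx d)^2=\Ec$. By \eqref{aprop} and Lemma~\ref{lem:W}~(b), $(\dx p)^2\le\frac19\lambda mbW+\Ec$. Therefore
\begin{equation}\label{quad}
2v\,\dx f+(\dx f)^2\le\lambda mbW+\Ec .
\end{equation}

\smallskip\noindent
\underline{Step 3. Proof of \eqref{keep}.}
By the choice of $\mu$, on $Q$ we have
\[
R-\rho-\theta'b\int\tilde r\,dx'\ge R-\Dc_\theta[r]-\mu(1+4\ell\theta)\ge\frac{\mu_0}2 .
\]
We insert \eqref{Lp}, \eqref{Lc}, \eqref{Ld}, and \eqref{quad} in \eqref{Rf}. The term $2\lambda mbW$ in $\rho W$ compensates the losses in \eqref{Lp} and \eqref{quad}, and we get
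\[
R[f]\ge\frac{\mu_0}2+\mu\chi^4W+\Ec+rW(1-\cos\vartheta)+r^\ell W(1+\cos\vartheta)+\theta'b\int\tilde r\,W\,dx' .
\]
For large $M$, the sum of the first three terms is positive. The fourth term is at least $r'$. Since $M\ell$ is an odd multiple of $\pi$, translation by $\ell$ changes the sign of $\cos\vartheta$. By Lemma~\ref{lem:W}~(d), the fifth term is therefore at least $(r')^\ell$.

Finally, an integration by parts gives
\begin{equation}\label{ibp}
\Big|\int rW\cos\vartheta\,dx\Big|\le\frac1M\int|\dx(rW)|\,dx\les M^{-1/2}\int\chi^4W\,dx .
\end{equation}
Hence $m[r']\le\int\tilde r\,W\,dx$ for large $M$. This proves \eqref{keep}.

\smallskip\noindent
\underline{Step 4. Proof of \eqref{a}--\eqref{d}.}
For fixed $x$, the function $W$ is periodic in $t$ with period $\Lambda/(3M^2)=o(1)$. Let $\overline{W^2}=O(M^2)$ denote the mean value of $W^2$. For every fixed $G\in C_c^1(\R^2)$, we then have
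\begin{equation}\label{avg}
\iint GW=\iint G+o(1),\qquad M^{-2}\iint GW^2=M^{-2}\,\overline{W^2}\iint G+o(1).
\end{equation}
In particular, \eqref{ibp} and \eqref{avg} give \eqref{a}, while \eqref{first} and \eqref{avg} give $\|\dx f\|_{L^1_{t,x}}=o(1)$.

By \eqref{first} and Lemma~\ref{lem:W}~(c), we have $\|\dx c+\dx d\|_{L^\infty_tL^2_x}=o(1)$. In the same way, with $C$ absolute,
\[
\|p\|_{L^\infty_tL^2_x}\le C\lambda^{3/4}M^{-1/4},\qquad\|p\|_{L^\infty_tH^1_x}\le(C+o(1))\lambda^{3/4}M^{3/4}.
\]
The first of these bounds completes the proof of \eqref{b}. Since
\[
\|\dx p\|_{H^{-3/4}}\le\|p\|_{H^{1/4}}\le\|p\|_{L^2}^{3/4}\|p\|_{H^1}^{1/4},
\]
we also obtain \eqref{c}.

Lastly, \eqref{first} gives
\[
\|\dx f\|_{L^2_{t,x}}^2=\frac1{18M^2}\iint a^2W^2(1-\cos2\vartheta)+o(1).
\]
The contribution of $\cos2\vartheta$ is $O(M^{-1/2})$, by an integration by parts in $x$. By \eqref{aprop} and the Cauchy-Schwarz inequality, $\int a^2dx\ge\ell m^2/2$. Thus \eqref{avg} and Lemma~\ref{lem:W}~(b) yield
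\[
\|\dx f\|_{L^2_{t,x}}^2\ge\frac{\lambda\ell}{36\pi m^*}\int m^2\,dt-o(1).
\]
Together with \eqref{energy} and \eqref{b}, this proves \eqref{d}.
\end{proof}

After one step, $m[r']$ varies strongly in time. The next lemma removes the factor $1/m^*$ from \eqref{d} by localizing in time.

\begin{lemma}\label{lem:step2}
Under the hypotheses of Lemma~\ref{lem:step}, and for any $0<\eps<\frac12$ and $\eps'>0$, there are $f\in C_c^\infty(\operatorname{int}Q)$ and a profile $r'$ on $I$ which satisfy \eqref{keep} and
\begin{gather*}
\iint r'\ge(1-\eps)\iint r,\qquad\iint R[f]\le\iint R-\frac{\lambda\ell}{500}\iint r,\\
\|\dx f\|_{L^1_{t,x}}+\|\dx f\|_{L^\infty_tH^{-1}_x}\le\eps',\qquad\|\dx f\|_{L^\infty_tH^{-3/4}_x}\le2C_0\lambda^{3/4}.
\end{gather*}
\end{lemma}

\begin{proof}
Since $m=m[r]$ is continuous, we can find finitely many disjoint compact intervals $I_i\subset I$ and nonzero cutoffs $\zeta_i\in C_c^\infty(\operatorname{int}I_i)$, with $0\le\zeta_i\le1$, such that
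\[
0<\max_{I_i}m\le2\min_{I_i}m,\qquad\sum_i\int\zeta_i^2m\,dt\ge\Big(1-\frac\eps2\Big)\int m\,dt .
\]
Apply Lemma~\ref{lem:step} on each $I_i\times[-\ell,3\ell]$ to the profile $\zeta_ir$. Let $f$ and $r'$ be the sums of the resulting perturbations and profiles. These have disjoint supports in time. Hence \eqref{keep} holds on $Q$, and the $L^\infty_t$-norms of the pieces do not add up. We have
\[
\frac{\int(\zeta_im)^2dt}{\sup(\zeta_im)}\geq\frac12\int\zeta_i^2m\,dt,
\]
and $144\pi<500$. All the claims therefore follow from \eqref{a}--\eqref{d} when $M$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rect}}

Choose a profile $r_0$ on $I$ with $r_0\le R_0/4$ and $\iint r_0\ge R_0|Q|/32$. Then $\Dc_{1/\ell}[r_0]\le R_0/2<R$ on $Q$. Let $0<\lambda\le1/(4\ell)$, and put
\[
n=\Big\lfloor\frac1{2\lambda\ell}\Big\rfloor\ge\frac1{4\lambda\ell}.
\]
We apply Lemma~\ref{lem:step2} $n$ times, each time to the subsolution and the profile produced by the previous step. At the $j$-th step we take $\theta=\ell^{-1}-2\lambda(j-1)\geq2\lambda$ and $\eps=1/(4n)$, and a number $\eps'=\eps_j'$ to be chosen below. Let $f_j$ and $r_j$ be the results, and let $F_j=f_1+\dots+f_j$, with $F_0=0$. We will take $f=F_n$.

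By \eqref{keep}, $R[F_n]\geq0$. Since $\iint r_j\ge\frac12\iint r_0$ for all $j\le n$,
\[
\iint R-\iint R[F_n]\ge n\,\frac{\lambda\ell}{1000}\iint r_0\ge10^{-6}R_0|Q| .
\]

For each $t$, we have
\[
\|\dx F_j\|_{H^{-3/4}}^2\le\|\dx F_{j-1}\|_{H^{-3/4}}^2+4C_0^2\lambda^{3/2}+2\eps_j'\|\dx F_{j-1}\|_{H^{-1/2}} .
\]
The function $F_{j-1}$ is smooth and is fixed before $\eps_j'$ is chosen. So we may take $\eps_j'\le\eta/(2n)$ so small that the last term is at most $\lambda^{3/2}$ for all $t$. Then $\|\dx F_n\|_{L^1_{t,x}}\le\eta/2$, and
\[
\|\dx F_n\|_{L^\infty_tH^{-3/4}_x}^2\le(4C_0^2+1)\,n\lambda^{3/2}\le(4C_0^2+1)\frac{\lambda^{1/2}}{2\ell}.
\]
The right-hand side is at most $\eta^2/4$ if $\lambda$ is small. The proposition follows with $c_0=10^{-6}$. \qed

\section{Proof of the main results}\label{sec:proofs}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We may assume that $s\le-\frac12$. Since $u\in C_tH^{-3}_x\cap L^\infty_tH^s_x$, the $H^s$-bound holds at every time, and $u\in C([0,T];H^{-1})$. For large $\kappa$, Lemma~\ref{lem:gauge} shows that $\phi=\Gc_\kappa[u]$ belongs to $C([0,T];L^2)$. It also shows that $\phi_M(t)\to\phi(t)$ in $L^2$, boundedly in $t$.

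We let $M\to\infty$ in \eqref{flux} and use Proposition~\ref{prop:flux}. This gives $\int\zeta'\|\phi\|_{L^2}^2\,dt=0$ for every $\zeta\in C_c^\infty((0,T))$. Hence $\|\phi(t)\|_{L^2}$ is constant on $[0,T]$.

By \eqref{limit}, $\|u(t)\|_{L^2}\in[0,\infty]$ is constant as well. It is finite, because $u\in L^2_{t,x}$. Thus $u$ is weakly continuous in $L^2$ and has constant norm, so $u\in C([0,T];L^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(i)}]
By Theorem~\ref{thm:rigid}, both solutions belong to $C([0,T];L^2(\X))$. Two distributional solutions in this class with the same initial datum coincide. This is the theorem of Zhou \cite{Zhou} on $\R$, and of Babin, Ilyin, and Titi \cite{BIT} on $\T$, where the conserved mean is first removed by a Galilean transformation.
\end{proof}

\subsection{Non-uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
We construct subsolutions $(v_q,R_q)$, $q\geq0$, starting from $(v,R)$. If $R_q\equiv0$, we leave the pair unchanged. Otherwise, since $R_q$ is continuous, nonnegative, and integrable, there are finitely many disjoint rectangles $Q_i$ such that
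\[
\min_{Q_i}R_q>0,\qquad\sum_i|Q_i|\min_{Q_i}R_q\ge\frac12\iint R_q .
\]
Apply Proposition~\ref{prop:rect} on each $Q_i$, and let $f_q$ be the sum of the perturbations. Set $v_{q+1}=v_q+\dx f_q$ and $R_{q+1}=R_q[f_q]$. This is a subsolution, and
\[
\iint R_{q+1}\le\Big(1-\frac{c_0}2\Big)\iint R_q .
\]
By taking the tolerances in Proposition~\ref{prop:rect} small, we ensure that
\[
\|\dx f_q\|_{L^\infty_tH^{-3/4}_x}\le2^{-q-1}\eta,\qquad2\Big|\iint v_q\,\dx f_q\Big|\le\iint R_q .
\]
Then \eqref{energy} gives
\[
\|\dx f_q\|_{L^2_{t,x}}^2\le2\iint R_q\le2\Big(1-\frac{c_0}2\Big)^q\iint R .
\]

It follows that $v_q$ converges in $L^2_{t,x}$ and in $C([0,T];H^{-3/4})$ to a function $u$ which satisfies the two stated bounds. Since $v_q^2\to u^2$ and $R_q\to0$ in $L^1_{t,x}$, the limit is a weak solution. Each $f_q$ vanishes near $t=0$ and $t=T$, so $u(0)=v(0)$ and $u(T)=v(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(ii)}]
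Let $\bar u\in C([0,T];H^1(\X))$ be the usual solution with initial datum $u_0$; see \cite{KPV93,Bourgain}. It is bounded and continuous. Let $\omega(x)=\sech x$ on $\R$, and $\omega(x)=2+\cos x$ on $\T$. In both cases $|\omega'|+|\omega'''|\les\omega$. For $\alpha,\mu>0$, define
\[
G(t,x)=e^{\mu t-1/t}\omega(x),\qquad v=\bar u+\alpha\,\dx G,\qquad R=\alpha\big(\LL G-2\bar u\,\dx G-\alpha(\dx G)^2\big).
\]
The pair $(v,R)$ is continuous, satisfies the equation in \eqref{sub}, and has $R\in L^1_{t,x}$. Since $\dt G\ge\mu G$,
\[
R\ge\alpha G\big(\mu-C-C\|\bar u\|_{L^\infty_{t,x}}-C\alpha\|G\|_{L^\infty_{t,x}}\big).
\]
Fix $\mu$ large. Then $(v,R)$ is a subsolution for all small $\alpha>0$. Theorem~\ref{thm:flex} gives a weak solution in $C([0,T];H^{-3/4})$ with
\[
u(0)=u_0,\qquad u(T)=\bar u(T)+\alpha\,\dx G(T).
\]
Different values of $\alpha$ give different solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(iii)}]
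A path in $C([0,T];H^{-3/4}(\T))$ with constant mean can be approximated in this space by smooth functions $v$ with constant mean. For such $v$, the function $\LL v$ has mean zero at every time. Hence
\[
R=\dx^{-1}\LL v-v^2+C
\]
is nonnegative for a large constant $C$, and $(v,R)$ is a subsolution. The density claim follows from Theorem~\ref{thm:flex}. For the last claim, take $v\not\equiv0$ with $v(0)=v(T)=0$, and $\eta<\|v\|_{L^\infty_tH^{-3/4}_x}$.
\end{proof}

\begin{remark}
Take $u_0=0$ in Theorem~\ref{thm:main}~(ii). For the solutions constructed above, $\Gc_\kappa[u(0)]=0$ and $\Gc_\kappa[u(T)]\ne0$ for every large $\kappa$. Thus the conservation law of Theorem~\ref{thm:rigid} also fails at $s=-\frac34$.
\end{remark}

\end{document}
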